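\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\sss}{\mathbf{s}}
\newcommand{\kb}{\overline{k}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Spec}{Spec}
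\newcommand{\ssk}{\smallskip}

\begin{document}

\title[Systems of $p$-adic quadratic forms]{Divided differences, Weil algebras,
and a linear bound for systems of $p$-adic quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11D72, 11D88, 11E08, 11T06, 13A35, 13D02}

\keywords{Artin's conjecture, systems of quadratic forms, $p$-adic fields, divided
differences, Weil algebra, scalar extension, acyclicity lemma}

\begin{abstract}
We prove that $r$ quadratic forms in at least $18r$ variables over any $p$-adic
field have a non-trivial common zero; for odd $p$, $16r$ variables suffice. Thus
{\em Artin's conjecture for systems of quadratic forms holds up to an absolute
constant factor}. Earlier bounds valid for all residue fields were quadratic in
$r$. The proof uses {\em divided differences} to contract the ring of functions
on a finite vector space to a truncated polynomial ring, where point counting
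can be replaced by an estimate of dimensions.
\end{abstract}

\maketitle

\section*{Introduction}

How many variables does one need in order to solve $r$ homogeneous quadratic
equations over a finite extension $K$ of $\Q_p$? Let $\beta(r;K)$ be the largest
$n$ for which some system of $r$ quadratic forms in $n$ variables over $K$ has
only the trivial zero. Taking $r$ copies of the anisotropic quaternary form, in
disjoint sets of variables, one sees that $\beta(r;K) \geq 4r$. Artin's
conjecture predicts equality. However, the upper bounds known for arbitrary $K$
are of size $2r^2$, so that even the order of growth has remained open (see the
survey \cite{HB10b}). In this paper we determine the order of growth (Theorem
\ref{MainTheorem}): {\em for all $r$ and all $K$,
$$
4r \leq \beta(r;K) < 16 r \quad (p \mbox{ odd}), \qquad \qquad
4r \leq \beta(r;K) < 18 r \quad (p=2).
$$}
We do not obtain the conjectured constant $4$.

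\ssk
To see where the difficulty lies, let $p$ be odd and start with a {\em single}
form. By Hensel's lemma it is enough to find a non-singular zero over the residue
field $k=\F_q$, and Gauss sums provide one as soon as the reduced form has rank
at least three. For a {\em system} $f_1,\ldots,f_r$ over $k$, the same
computation shows that the number $N$ of zeros satisfies
$$
\bigl| \, q^{r-n} N - 1 \, \bigr| \leq
\sum_{0 \not= \lambda \in k^r} q^{-\frac{1}{2} \rk (\lambda_1 f_1 + \ldots + \lambda_r f_r)} .
$$
A good choice of coordinates over $K$ gives control of the dimension of the
varieties on which the rank drops, and this suffices when $q$ is very large
compared with $r$. For fixed $q$ the estimate breaks down: already for $r$ forms
of rank $t$ in disjoint sets of variables, its right hand side is
$(1+(q-1)q^{-t/2})^r - 1$, which grows exponentially with $r$. We need an
argument that produces a rational point from information on dimensions alone.

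\ssk
Our first step has a parallel in Bertram's simplicial differential calculus
\cite{Be13}. There, divided differences are interpreted as coordinates on the
family of rings
$$
\B^\sss = k[X]/\bigl( (X-s_0) \cdots (X-s_m) \bigr).
$$
For distinct nodes $s_i$ this is a direct product of copies of $k$. As the nodes
collapse, it contracts, in any characteristic, to the Weil algebra
$k[X]/(X^{m+1})$, which has more symmetries. Let us take as nodes {\em all}
elements of $k$, multiplied by a parameter $\tau$. This gives the ring
$k[X]/(X^q - \tau^{q-1}X)$. For $\tau=1$, its $n$-th tensor power is the ring of
functions on $k^n$, and for $\tau = 0$ it is
$$
k[x_1,\ldots,x_n]/(x_1^q,\ldots,x_n^q).
$$
After scalar extension to the algebraic closure $\kb$, the whole group
$\GL_n(\kb)$ acts on the latter ring. Passing from one end of the family to the
other, we get a criterion in which the size of $k$ no longer appears
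(Proposition \ref{Criterion}): {\em if, for some maximal minor $\Delta$ of the
Jacobian matrix,
$$
(f_1 \cdots f_r)^{p-1} \, \Delta \notin (x_1^p,\ldots,x_n^p),
$$
then the system has a non-singular zero over $k$.}

\ssk
The main work is to verify this condition (Chapter 2). We extend scalars once
more, to a polynomial ring whose variables are the coefficients of two linear
combinations of the $f_i$, and define a complex over this ring. The cohomology of
its fibers plays the role of the Gauss sums, and the acyclicity lemma, which
depends only on dimensions, replaces their summation. Together with a descent
argument, this yields (Theorem \ref{FiniteFieldTheorem}, stated here for odd
$p$): {\em if, for every $s$, no $s$ independent linear combinations of the $f_i$
vanish on a subspace of $k^n$ of codimension less than $8s$, then the system has
a non-singular zero over $k$.} The classical minimization procedure supplies this
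hypothesis (Chapter 3). Combining the main theorem with the Hasse principle of
Rydin Myerson \cite{RM18}, we also find (Corollary \ref{GlobalCorollary}): {\em a
smooth complete intersection of $r$ quadrics over $\Q$, in at least $18r$
variables, has a rational point as soon as it has a real point.}

\ssk
Here is what was known before. The equality $\beta(r;K)=4r$ is classical for
$r=1$, and is due to Dem'yanov for $r=2$ (see \cite{BLM62}). For given $r$, it
holds for $K=\Q_p$ with $p$ large by Ax and Kochen \cite{AK65}, and Heath-Brown
\cite{HB10a} proved it whenever $q \geq (2r)^r$. Without a condition on the
residue field, bounds of order $r^2$ were found by Schmidt \cite{Sch80} and Leep
\cite{Le84}, and Martin \cite{Ma97} showed that $\beta(r;K) \leq 2r^2+2$. As far
as we know, only the constant term has been improved since (see \cite{HB10b}).
The work closest to ours is \cite{HB10a}: we share with it the use of
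minimization, which goes back to \cite{BLM62}, and the study of the varieties of
forms of small rank. Several of our tools are known in other contexts. Lemma
\ref{ContractionLemma} is a case of Alon's Combinatorial Nullstellensatz
\cite{Al99}, with the proof by interpolation given in \cite{La10} and
\cite{KP12}. Without the factor $\Delta$, the condition displayed above is
Fedder's criterion for $F$-purity \cite{Fe83}. Our complex is modelled on Tate's
resolution \cite{Ta57} and on Carlson's rank varieties \cite{Ca83}, and the
descent argument follows Derksen's comparison of slice rank with $G$-stable rank
\cite{De22}.

\ssk
Two questions are left open. The first is the exact value of $\beta(r;K)$ for
small residue fields. The second is whether, for each fixed degree $d \geq 3$, a
number of variables linear in $r$ suffices for $r$ forms of degree $d$. We
comment on both at the end of the paper.

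\begin{notation}
Throughout, $k$ is a finite field with $q$ elements and of characteristic $p$,
and $\kb$ is its algebraic closure. A {\em system} is an $r$-tuple
$f=(f_1,\ldots,f_r)$, $r \geq 1$, of quadratic forms in $x=(x_1,\ldots,x_n)$. Its
polar forms are
$$
B_i(x,y) := f_i(x+y)-f_i(x)-f_i(y) = \sum_j \frac{\partial f_i}{\partial x_j}(x) \, y_j ,
$$
and we write $f_\lambda := \sum \lambda_i f_i$ and
$B_\lambda := \sum \lambda_i B_i$. A {\em maximal minor} is an $r \times r$ minor
of the Jacobian matrix of $f$, and a point is {\em non-singular} if some maximal
minor does not vanish there. For a power $Q$ of $p$, we put
$\mm^{[Q]} := (x_1^Q,\ldots,x_n^Q)$.
\end{notation}

\section{Divided differences over a finite field}

\subsection{From functions to jets}

For distinct $s_0,\ldots,s_m \in k$ and $P \in k[X]$, the divided difference
\begin{equation}\label{DivDiff}
[s_0,\ldots,s_m;P] = \sum_{j=0}^m \frac{P(s_j)}{\prod_{i \not= j}(s_j - s_i)}
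\end{equation}
is, by Lagrange interpolation, the coefficient of $X^m$ in the representative of
degree at most $m$ of the class of $P$ in $\B^\sss$. In particular,
\begin{equation}\label{DivDiffMonomial}
[s_0,\ldots,s_m;X^e] = 0 \quad (e<m), \qquad \qquad [s_0,\ldots,s_m;X^m]=1 .
\end{equation}
These values do not depend on the nodes, so they can be read off at $\sss = 0$.

\begin{lemma}\label{ContractionLemma}
Let $P \in k[x_1,\ldots,x_n]$ be a polynomial whose homogeneous part of highest
degree does not belong to $\mm^{[q]}$. Then $P(a) \not= 0$ for some $a \in k^n$.
\end{lemma}

\begin{proof}
By assumption, $P$ contains a monomial $x^\alpha$ of maximal degree with all
$\alpha_j \leq q-1$. For each $j$, choose $\alpha_j + 1$ distinct nodes in $k$,
and apply the corresponding divided difference in the variable $x_j$. Any other
monomial $x^\gamma$ of $P$ has $\gamma_j < \alpha_j$ for some $j$. Hence, by
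(\ref{DivDiffMonomial}), the result is the coefficient of $x^\alpha$, which is
not zero. By (\ref{DivDiff}), it is also a linear combination of values of $P$ on
$k^n$.
\end{proof}

\subsection{A criterion for non-singular zeros}

The following standard property of the Frobenius map allows us to replace $q$ by
$p$.

\begin{lemma}\label{FrobeniusLemma}
Let $Q \geq 1$ be a power of $p$, and $g,h \in k[x_1,\ldots,x_n]$. If
$g \notin \mm^{[p]}$ and $h \notin \mm^{[Q]}$, then $g h^p \notin \mm^{[pQ]}$.
\end{lemma}

\begin{proof}
Write $g = \sum_\alpha x^\alpha g_\alpha^p$, with $\alpha$ running over
$\{0,\ldots,p-1\}^n$. Since $g \notin \mm^{[p]}$, some $g_\alpha$ has a non-zero
constant term. It is then invertible modulo $\mm^{[Q]}$, so $g_\alpha h$ contains
a monomial $x^\gamma$ with all $\gamma_j < Q$. The monomial
$x^{\alpha + p \gamma}$ occurs in
$g h^p = \sum_\alpha x^\alpha (g_\alpha h)^p$, and all its exponents are less
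than $pQ$.
\end{proof}

\begin{proposition}\label{Criterion}
Let $f$ be a system over $k$, and assume that
\begin{equation}\label{NonVanishing}
(f_1 \cdots f_r)^{p-1} \, \Delta \notin \mm^{[p]}
\end{equation}
for some maximal minor $\Delta$. Then, for every $c \in k^r$, there is a
non-singular point $a \in k^n$ with $f(a)=c$.
\end{proposition}

\begin{proof}
Let $\omega := f_1 \cdots f_r$. We have $\omega^{p-1} \notin \mm^{[p]}$ and
$\omega^{pQ-1} = \omega^{p-1} (\omega^{Q-1})^p$. By induction, starting from
$Q=1$, the preceding lemma gives $\omega^{Q-1} \notin \mm^{[Q]}$ for all powers
$Q$ of $p$. One more application of it gives
$$
\Delta \, \omega^{q-1} = (\Delta \, \omega^{p-1}) \, (\omega^{q/p-1})^p \notin \mm^{[q]} .
$$
Up to sign, this is the part of highest degree of
$P := \Delta \prod_{i=1}^r \bigl( 1 - (f_i - c_i)^{q-1} \bigr)$. By Lemma
\ref{ContractionLemma}, there is $a \in k^n$ with $P(a) \not= 0$, that is, with
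$\Delta(a) \not= 0$ and $f(a)=c$.
\end{proof}

Condition (\ref{NonVanishing}) is unchanged by extension of the base field. We
are therefore free to check it over $\kb$.

\section{The homological point of view}

\subsection{Slope and rank}

\begin{definition}
Let $f$ be a system over a field $F$. A {\em null pair over $F$} is a pair of
linear subspaces $S \subset F^r$, $L \subset F^n$ such that $B_\lambda(x,y)=0$ for
all $\lambda \in S$ and $x,y \in L$. We say that $f$ {\em has slope at least $m$
over $F$} if every null pair over $F$ satisfies
$$
\codim L \geq m \dim S .
$$
\end{definition}

In the rest of this chapter the base field is $\kb$, and {\em $f$ is a system of
slope at least $4$ over $\kb$}. We are going to show that it satisfies
(\ref{NonVanishing}). The hypothesis is used only through the next two lemmas
(for the first one, compare \cite{HB10a}).

\begin{lemma}\label{RankLemma}
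Let $L \subset \kb{}^n$ be a subspace of codimension $c$, and let $t \geq 0$. Then
$$
\dim \{ \lambda \in \kb{}^r \mid \, \rk (B_\lambda|_L) \leq t \} \leq \frac{c+t}{4} \, .
$$
\end{lemma}

\begin{proof}
Let $X$ be an irreducible component of this variety, and let $t' \leq t$ be the
maximal rank on $X$. Choose a smooth point $\lambda \in X$ where the rank is
$t'$, and let $L' \subset L$ be the radical of $B_\lambda|_L$. Fix a basis of a
complement of $L'$ in $L$; the Gram matrix $G$ of $B_\lambda$ in this basis is
invertible. Given $e,e' \in L'$, border the Gram matrix by the row belonging to
$e$ and the column belonging to $e'$. The resulting determinant of size $t'+1$
vanishes on $X$, and its derivative at $\lambda$ in a direction $\nu$ is
$\det (G) \, B_\nu(e,e')$. Hence $B_\nu(e,e')=0$ for all $\nu \in T_\lambda X$.
Thus $(T_\lambda X, L')$ is a null pair, and $4 \dim X \leq \codim L' = c+t'$.
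\end{proof}

\begin{lemma}\label{HeightLemma}
Let $p$ be odd, and let $L \subset \kb{}^n$ be a subspace of codimension $c$. Then
the restrictions of $f_1,\ldots,f_r$ to $L$ generate an ideal of height at least
$r - c/4$.
\end{lemma}

\begin{proof}
Let $Y \subset L$ be the zero set of these forms. Let $\F_Q$ run through the
finite fields over which $f$, $L$ and all irreducible components of $Y$ are
defined, and let $\psi$ be a non-trivial additive character of $\F_Q$. Then
$$
| Y(\F_Q) | = Q^{-r} \sum_{\lambda \in \F_Q^r} \ \sum_{x \in L(\F_Q)} \psi(f_\lambda(x)) .
$$
If $B_\lambda|_L$ has rank $t$, the inner sum has absolute value
$Q^{\dim L - t/2}$. By Lemma \ref{RankLemma}, there are $O(Q^{(c+t)/4})$ such
$\lambda$, with a constant independent of $Q$. Therefore
$|Y(\F_Q)| = O(Q^{\dim L - r + c/4})$. On the other hand,
$|Y(\F_Q)| \geq (1+o(1)) \, Q^{\dim Y}$ as $Q \to \infty$, by the Lang--Weil
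estimate \cite{LW54}. Hence $\dim Y \leq \dim L - r + c/4$.
\end{proof}

\subsection{Three elementary complexes}

For a finite family of variables $u=(u_1,\ldots,u_m)$, we denote by
$$
A(u) := \kb[u_1,\ldots,u_m]/(u_1^p,\ldots,u_m^p)
$$
the corresponding Weil algebra. Linear changes of variables act on $A(u)$, and
$g^p=0$ for every $g \in A(u)$ without constant term. We will also use two kinds
of exterior variables, $\theta_j$ and $\eta_i$, which anticommute and have square
zero. The {\em degree} is defined by
$$
\deg u_j = 1, \qquad \deg \theta_j = p-1, \qquad \deg \eta_i = p-2 ,
$$
and the {\em parity} of a monomial is that of its number of exterior factors. By
a {\em complex} we mean a module graded by degree and parity, with an odd
endomorphism $d$ of degree $p$ such that $d^2=0$. We write $H^D$ for the part of
degree $D$ of $\ker d / \mathrm{im}\, d$. Tensor products are formed with the
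usual sign rule, and over $\kb$ the K\"unneth formula holds.

\begin{lemma}\label{SemicontLemma}
Let $(C,d)$ be a finite-dimensional complex over $\kb$ with an additional
$\Z$-grading, called weight. Assume that $d=d_0+d'$, where $d_0$ is homogeneous
of weight $\kappa$ and $d'$ is a sum of terms of larger weight. Then $d_0^2=0$,
and $\dim H^D(C,d) \leq \dim H^D(C,d_0)$ for all $D$.
\end{lemma}

\begin{proof}
For $\tau \not= 0$, let $\phi_\tau$ act by $\tau^j$ in weight $j$. Then
$d_\tau := \tau^{-\kappa} \phi_\tau \, d \, \phi_\tau^{-1}$ is a polynomial in
$\tau$ with constant term $d_0$. Hence $d_0^2=0$, and in each degree the rank of
$d_0$ is at most that of $d$. The claim follows from
\begin{equation}\label{RankFormula}
\dim H^D = \dim C^D - \rk (d|_{C^D}) - \rk (d|_{C^{D-p}}) . \qedhere
\end{equation}
\end{proof}

\begin{lemma}\label{BilinearLemma}
Let $B$ be a non-degenerate bilinear form in $t$ variables. The cohomology of
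$A(u) \otimes \Lambda(\theta_1,\ldots,\theta_t)$, with differential the
multiplication by $B(u,\theta)$, is concentrated in degree $t(p-1)$.
\end{lemma}

\begin{proof}
After a linear change of the $\theta_j$ we have
$B(u,\theta)=\sum u_j \theta_j$, so the K\"unneth formula reduces the claim to
$t=1$. In this case the cohomology is spanned by $u^{p-1}$ and $\theta$.
\end{proof}

\begin{lemma}\label{QuadraticLemma}
Let $g$ be a quadratic form in $t$ variables $v$, with non-degenerate polar form.
The cohomology of $A(v) \otimes \Lambda(\eta)$, with one exterior variable $\eta$
and differential
$$
g \, \eta + g^{p-1} \frac{\partial}{\partial \eta} \, ,
$$
vanishes in degrees less than $t(p-1)/2$.
\end{lemma}

\begin{proof}
We use the well-known multiplication rule for Jordan blocks in characteristic $p$
(cf.\ \cite{HM93}), and prove what is needed. A finite-dimensional graded module
over $\kb[z]/(z^p)$, where $\deg z = 2$, is a direct sum of cyclic graded
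modules, called {\em blocks}. A block of length $\ell$, generated in degree $b$,
has {\em center} $b+\ell-1$; it is free if and only if $\ell = p$. Call a module
{\em centered at $c$} if all its non-free blocks have center $c$. By the
Krull--Schmidt theorem, this property passes to graded direct summands.

Let $z$ act on tensor products by $z \otimes 1 + 1 \otimes z$. We claim that
{\em the tensor product of modules centered at $c$ and at $c'$ is centered at
$c+c'$.} Write $J_\ell$ for the block of length $\ell$ and center $0$. For any
module $M$, the module $J_p \otimes M$ is free, being a successive extension of
shifts of $J_p$. Next,
\begin{equation}\label{ClebschGordan}
J_\ell \otimes J_2 \cong J_{\ell+1} \oplus J_{\ell-1} \qquad (1 \leq \ell \leq p-1).
\end{equation}
This is clear for $\ell=1$. For $\ell \geq 2$, the left hand side is a shift of
$\kb[y,y']/(y^\ell,y'^2)$, with $z=y+y'$. Put $e:=y-(\ell-1)y'$. Since
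$z-e=\ell y'$ and $\ell \not= 0$ in $\kb$, the elements $1$ and $e$ generate this
module. They are killed by $z^{\ell+1}$ and $z^{\ell-1}$, respectively, and
comparison of dimensions gives (\ref{ClebschGordan}). It follows that tensoring
with $J_2$ preserves the class of modules centered at $0$, and that $J_\ell$ is a
direct summand of $J_2^{\otimes (\ell-1)}$ for $\ell \leq p-1$. This proves the
claim.

Now let $z$ act on $A(v)$ by $g$. If $p$ is odd, we may assume $g=\sum v_j^2$.
The even and the odd powers of $v_j$ span two blocks of $A(v_j)$, both with center
$(p-1)/2$. If $p=2$, squares of linear forms vanish in $A(v)$, and we may assume
$g=v_1v_2+\ldots+v_{t-1}v_t$. The blocks of $A(v_1,v_2)$ are spanned by
$\{1,v_1v_2\}$, $\{v_1\}$ and $\{v_2\}$, and have center $1$. In both cases, the
claim shows that $A(v)$ is centered at $t(p-1)/2$.

The complex is a direct sum over the blocks of $A(v)$. A free block contributes
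no cohomology. A block of length $\ell \leq p-1$, generated in degree $b$,
contributes the kernel of $z$, in degree $b+2(\ell-1)$, and $\eta$ times the
cokernel of $z$, in degree $b+p-2$. Both degrees are at least
$b+\ell-1 = t(p-1)/2$.
\end{proof}

\begin{lemma}\label{KoszulLemma}
Let $g_1,\ldots,g_m$ be quadratic forms in variables $w$, generating an ideal of
height $h$ in $\kb[w]$. The cohomology of
$A(w) \otimes \Lambda(\eta_1,\ldots,\eta_m)$, with differential the
multiplication by $\sum g_i \eta_i$, vanishes in degrees less than $h(p-2)$.
\end{lemma}

\begin{proof}
After a generic linear change of the $\eta_i$, the forms $g_1,\ldots,g_h$ are a
regular sequence in $\kb[w]$. Give weight $1$ to $\eta_{h+1},\ldots,\eta_m$ and
weight $0$ to all other variables. By Lemma \ref{SemicontLemma} and the K\"unneth
formula, it is enough to treat the case $m=h$. The complex is then the Koszul
resolution of $\kb[w]/(g_1,\ldots,g_h)$, tensored with $A(w)$. Thus the classes
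with $h-j$ exterior factors form the space
$$
\mathrm{Tor}_j^{\kb[w]} \bigl( \kb[w]/(g_1,\ldots,g_h), \, A(w) \bigr),
$$
and a class of degree $e$ in $w$ has degree $e+2j$ for the natural grading of
this space. Computing it instead from the Koszul resolution of $A(w)$, on the
sequence $(w_i^p)$, we see that it vanishes in degrees less than $pj$. Hence a
non-zero class has $e \geq j(p-2)$, and its degree in our complex is
$e+(h-j)(p-2) \geq h(p-2)$.
\end{proof}

\subsection{Scalar extension to a polynomial ring}

Let
$$
R := \kb[\lambda_1,\ldots,\lambda_r,\mu_1,\ldots,\mu_r].
$$
If $C$ is a complex which is free of finite rank over $R$ (with $R$ in degree
$0$), we let $Z_D \subset \Spec R$ be the set of primes $\pp$ such that the fiber
of $C$ at $\pp$ has non-zero cohomology in degree $D$. By (\ref{RankFormula}),
$Z_D$ is closed, so its dimension is that of its set of $\kb$-points. The
following is a form of the acyclicity lemma of Peskine and Szpiro \cite{PS73}.

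\begin{lemma}\label{AcyclicityLemma}
Let $D_0$ be an integer such that $\codim Z_D \geq (D_0-D)/p$ whenever $Z_D$ is
not empty. Then $H^D(C)=0$ for all $D<D_0$.
\end{lemma}

\begin{proof}
Suppose that the least $D$ with $H^D(C) \not= 0$ is smaller than $D_0$. Localize
at an associated prime $\pp$ of $H^D(C)$, and keep only the terms whose degree is
congruent to $D$ modulo $p$. After splitting off a contractible summand, we may
assume that $d$ vanishes modulo $\pp$. Let $D-jp$, with $j \geq 0$, be the lowest
degree of a non-zero term. Then $\pp \in Z_{D-jp}$, whence
$\hgt \pp \geq (D_0-D)/p + j > j$. Let $N$ be the cokernel of
$d:C^{D-p} \to C^D$. By minimality of $D$, the sequence
$$
0 \to C^{D-jp} \to \ldots \to C^{D-p} \to C^D \to N \to 0
$$
is a free resolution over $R_\pp$. By the Auslander--Buchsbaum formula, $N$ has
depth at least $\hgt \pp - j > 0$. But $N$ contains $H^D(C)_\pp$, so the maximal
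ideal is associated to $N$, a contradiction.
\end{proof}

We apply this to the following complex. Put $\delta f_i := B_i(x,\theta)$, an
element of degree $p$, and
$$
C := R \otimes A(x) \otimes \Lambda(\theta_1,\ldots,\theta_n,\eta_1,\ldots,\eta_r),
$$
\begin{equation}\label{Differential}
d := \sum_{i=1}^r f_i \, \eta_i + \sum_{i=1}^r \mu_i \, \delta f_i +
f_\lambda^{p-1} \sum_{i=1}^r \lambda_i \frac{\partial}{\partial \eta_i} \, .
\end{equation}
All three terms have degree $p$. The sum $\xi$ of the first two is multiplication
by an element linear in the exterior variables, and
$\iota := \sum \lambda_i \, \partial / \partial \eta_i$ is a contraction. Thus
$\xi^2=\iota^2=0$ and $\xi \iota + \iota \xi = f_\lambda$, so that
$d^2 = f_\lambda^p = 0$. The construction is compatible with linear changes of
the $x_j$ (applied also to the $\theta_j$), and with linear changes of the $f_i$
(the contragredient change being applied to $\eta$, $\lambda$ and $\mu$).

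\begin{proposition}\label{FiberProposition}
Let $\lambda,\mu \in \kb{}^r$. Let $t_1$ be the rank of $B_\mu$ and $L_1$ its
radical, and let $t_2$ be the rank of $B_\lambda|_{L_1}$. Then the cohomology of
the fiber of $C$ at $(\lambda,\mu)$ vanishes in degrees less than
$$
r(p-2) + \frac{p}{4} \, (2t_1+t_2) .
$$
\end{proposition}

\begin{proof}
Let $L_2$ be the radical of $B_\lambda|_{L_1}$. Choose coordinates $x=(u,v,w)$
such that $L_1 = \{ u=0 \}$ and $L_2 = \{ u=v=0 \}$, and split
$\theta=(\theta_u,\theta_v,\theta_w)$ accordingly. Then
$\sum \mu_i \, \delta f_i = B(u,\theta_u)$ with a non-degenerate bilinear form $B$
in $t_1$ variables.

Assume first that $\lambda \not= 0$. By a linear change of the $f_i$, we arrange
that $\lambda=(1,0,\ldots,0)$. We have
$$
f_1(0,v,w) = g(v) + f_1(0,0,w),
$$
where $g$ is a form in $t_2$ variables with non-degenerate polar form. The form
$f_1(0,0,w)$ has polar form zero. It is therefore zero if $p$ is odd, and a sum
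of squares if $p=2$; in both cases it vanishes in $A(x)$. Now introduce weights
as follows:
$$
\begin{array}{c|ccccccc}
\mbox{variable} & u & v & w & \theta_u & \theta_v,\theta_w & \eta_1 & \eta_2,\ldots,\eta_r \\
\hline
\mbox{weight} & 3 & 1 & 0 & p-3 & 0 & p-2 & p
\end{array}
$$
In $A(x)$, the form $f_1$ is the sum of $g(v)$, of weight $2$, and of terms of
weight at least $3$. For $i \geq 2$, the form $f_i$ is the sum of $f_i(0,0,w)$ and
of terms of positive weight. Hence all terms of $d$ have weight at least $p$, and
the part of weight $p$ is
$$
d_0 = B(u,\theta_u) +
\Bigl( g(v) \, \eta_1 + g(v)^{p-1} \frac{\partial}{\partial \eta_1} \Bigr) +
\sum_{i=2}^r f_i(0,0,w) \, \eta_i .
$$
With this differential, the fiber is the tensor product of the complexes from
Lemmas \ref{BilinearLemma}, \ref{QuadraticLemma} and \ref{KoszulLemma}, and of
$\Lambda(\theta_v,\theta_w)$ with differential zero. By the K\"unneth formula and
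Lemma \ref{SemicontLemma}, the cohomology of $d$ vanishes in degrees less than
\begin{equation}\label{ThreeTerms}
t_1(p-1) + \frac{t_2(p-1)}{2} + h(p-2),
\end{equation}
where $h$ is the height of the ideal generated by the restrictions of
$f_2,\ldots,f_r$ to $L_2$. We may include $f_1$ among these forms without changing
(\ref{ThreeTerms}): its restriction is zero if $p$ is odd, and $h$ plays no role
if $p=2$.

If $\lambda=0$, then $t_2=0$ and there are no variables $v$. We give weight $p$ to
all the $\eta_i$. The middle term of $d_0$ is then absent, the last sum starts at
$i=1$, and we get (\ref{ThreeTerms}) again.

Since $\codim L_2 = t_1+t_2$, we have
$h(p-2) \geq \bigl(r-\frac{t_1+t_2}{4}\bigr)(p-2)$. This is Lemma
\ref{HeightLemma} for odd $p$, and it is trivial for $p=2$. Thus
(\ref{ThreeTerms}) is at least
$$
r(p-2) + \frac{3p-2}{4} \, t_1 + \frac{p}{4} \, t_2 ,
$$
and the claim follows because $3p-2 \geq 2p$.
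\end{proof}

\begin{theorem}\label{NonVanishingTheorem}
If $f$ has slope at least $4$ over $\kb$, then there is a maximal minor $\Delta$
such that $(f_1 \cdots f_r)^{p-1} \Delta \notin \mm^{[p]}$.
\end{theorem}

\begin{proof}
First, we bound the dimension of $Z_D$. Put $E := (D-r(p-2))/p$. By the preceding
proposition, every point $(\lambda,\mu)$ of $Z_D$ satisfies $2t_1+t_2 \leq 4E$.
Consider the locally closed part of $Z_D$ on which $t_1$ has a given value. By
Lemma \ref{RankLemma}, $\mu$ varies there in a set of dimension at most $t_1/4$.
For fixed $\mu$, the same lemma, applied to $L_1$ and to $t=4E-2t_1$, shows that
$\lambda$ varies in a set of dimension at most $E-t_1/4$. Hence
$\dim Z_D \leq E$, that is,
$$
\codim Z_D \geq 2r - E = \frac{D_0-D}{p} \, , \qquad \mbox{where } D_0 := r(3p-2).
$$
By Lemma \ref{AcyclicityLemma}, $H^D(C)=0$ for all $D<D_0$.

Next, consider in $A(x) \otimes \Lambda(\theta)$ the products
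$$
e = f_1^{a_1} \cdots f_r^{a_r} \, (\delta f_1)^{b_1} \cdots (\delta f_r)^{b_r} .
$$
Such a product has degree $2\sum a_i + p \sum b_i$, and it vanishes unless all
$a_i \leq p-1$ and all $b_i \leq 1$. The empty product is not zero, so we can
choose a non-zero product $e$ of maximal degree. It is killed by all $f_i$ and all
$\delta f_i$, and it does not involve the $\eta_i$. Therefore $de=0$. Moreover,
$e$ is not a coboundary: by (\ref{Differential}), the image of $d$ lies in the
ideal generated by the $\lambda_i$, $\mu_i$ and $\eta_i$, and $e$ does not. It
follows that
$$
2\sum a_i + p \sum b_i \geq D_0 = 2r(p-1) + pr ,
$$
which forces $a_i=p-1$ and $b_i=1$ for all $i$. Thus
$(f_1 \cdots f_r)^{p-1} \, \delta f_1 \cdots \delta f_r \not= 0$. This proves the
theorem, since the coefficients of $\delta f_1 \cdots \delta f_r$ with respect to
the monomials in $\theta$ are the maximal minors.
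\end{proof}

\section{The $p$-adic zeros}

\subsection{Descent to the residue field}

Minimization controls only the null pairs that are defined over $k$. To pass to
$\kb$, we use the following theorem of Kempf (\cite{Ke78}, Theorem 4.2 and
Corollary 4.3). {\em Let a connected reductive group $G$ act on an affine variety
$X$, and let $Y \subset X$ be a closed invariant subvariety, everything being
defined over a perfect field. If $P$ is a rational point of $X$ whose geometric
orbit closure meets $Y$, then there is a one-parameter subgroup $\gamma$ of $G$,
defined over that field, such that $\lim_{\tau \to 0} \gamma(\tau) P$ exists and
belongs to $Y$.}

\begin{lemma}\label{DescentLemma}
A system of slope at least $8$ over $k$ has slope at least $4$ over $\kb$.
\end{lemma}

\begin{proof}
Let $X$ be the space of triples $(B,M,z)$, where $B$ is an $r$-tuple of symmetric
$n \times n$-matrices, $M$ is an $n \times n$-matrix and $z$ is a scalar. The
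group $\GL_n \times \GL_r$ acts on $X$ by
$$
(T,U) \cdot (B,M,z) :=
\Bigl( \bigl( \sum_j U_{ij} \, T B_j T^t \bigr)_i \, , \ TM \, , \
\det(T)^{-1} \det(U)^{-4} z \Bigr).
$$
Let $Y := \{ z=0 \}$ and $P := (B,I,1)$, where $B$ consists of the Gram matrices
of the polar forms of $f$. A one-parameter subgroup $(T(\tau),U(\tau))$ is given
by bases of row vectors $e_1,\ldots,e_n$ and $\nu_1,\ldots,\nu_r$ over its field
of definition, together with integers $a_j$ and $b_i$, via
$e_j T(\tau) = \tau^{a_j} e_j$ and $\nu_i U(\tau) = \tau^{-b_i} \nu_i$. It moves
$P$ to a limit in $Y$ if and only if
\begin{equation}\label{Weights}
\begin{gathered}
a_j \geq 0 \ \mbox{ for all } j, \qquad \sum_j a_j < 4 \sum_i b_i , \\
a_j + a_l \geq b_i \ \mbox{ whenever } B_{\nu_i}(e_j,e_l) \not= 0 .
\end{gathered}
\end{equation}

Suppose that $(S,L)$ is a null pair over $\kb$ with $\codim L < 4 \dim S$. Extend
bases of $L$ and of $S$ to bases $(e_j)$ and $(\nu_i)$. Put $a_j=0$ if
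$e_j \in L$ and $a_j=1$ otherwise, and put $b_i=1$ if $\nu_i \in S$ and $b_i=0$
otherwise. Then (\ref{Weights}) holds, so the orbit closure of $P$ meets $Y$. By
Kempf's theorem, (\ref{Weights}) also holds for some bases defined over $k$ and
some integers $a_j$, $b_i$. With these new data, define for real $y>0$
$$
S_y := \mathrm{span} \{ \nu_i \mid \, b_i > y \}, \qquad
L_y := \mathrm{span} \{ e_j \mid \, a_j \leq y/2 \} .
$$
This is a null pair over $k$, hence $\codim L_y \geq 8 \dim S_y$. Integrating over
$y \in (0,\infty)$, we get
$2 \sum a_j \geq 8 \sum \max(b_i,0) \geq 8 \sum b_i$, in contradiction with
(\ref{Weights}).
\end{proof}

\begin{theorem}\label{FiniteFieldTheorem}
Let $f$ be a system of slope at least $8$ over a finite field $k$. Then, for every
$c \in k^r$, the equation $f(a)=c$ has a non-singular solution $a \in k^n$.
\end{theorem}

\begin{proof}
Combine Lemma \ref{DescentLemma}, Theorem \ref{NonVanishingTheorem} and
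Proposition \ref{Criterion}.
\end{proof}

\subsection{Minimal systems}

For $T \in \GL_n$ and $U \in \GL_r$, we write $U f T$ for the system whose $i$-th
form is $\sum_j U_{ij} f_j(Tx)$. As in \cite{BLM62}, we will select among these
systems by means of an invariant.

\begin{lemma}\label{InvariantLemma}
Let $n \geq r$. There are a non-zero polynomial $\mathcal{J}$ over $\Z$ in the
coefficients of a system, and an integer $m>0$ with $r \mid nm$, such that
$$
\mathcal{J}(UfT) = \det(T)^{2m} \, \det(U)^{nm/r} \, \mathcal{J}(f).
$$
\end{lemma}

\begin{proof}
Let $P_f(\lambda)$ be the determinant of the Gram matrix of $B_\lambda$. It is a
form of degree $n$ in $\lambda$, and
$P_{UfT}(\lambda) = \det(T)^2 P_f(U^t \lambda)$. For the diagonal system
$f_i = \sum_j j^i x_j^2$, it is a product $P = l_1 \cdots l_n$ of linear forms,
any $r$ of which are independent. By Hadamard's inequality, the product of the
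norms of any $r$ of the forms $l_j \circ U$ is bounded away from zero as $U$ runs
over $\SL_r(\C)$. Hence so is the product of all $n$ norms. By compactness, the
norm of a product of $n$ linear forms is at least a positive constant times the
product of their norms. Thus the closure of the $\SL_r(\C)$-orbit of $P$ does not
contain $0$.

By Hilbert's description of the null cone, there is therefore a homogeneous
$\SL_r$-invariant $I$ of forms of degree $n$, of some degree $m>0$, with
$I(P) \not= 0$. Since the space of invariants is defined over $\Q$, we may take
$I$ with integer coefficients. Under $\GL_r$ it is multiplied by a power of the
determinant, and scalar matrices show that the exponent is $nm/r$. Put
$\mathcal{J}(f) := I(P_f)$.
\end{proof}

\begin{theorem}\label{MainTheorem}
Let $K$ be a finite extension of $\Q_p$. Assume that $n \geq 16r$ if $p$ is odd,
and that $n \geq 18r$ if $p=2$. Then any $r$ quadratic forms in $n$ variables over
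$K$ have a non-trivial common zero in $K^n$.
\end{theorem}

\begin{proof}
Let $\OO$ be the ring of integers of $K$, $\pi$ a uniformizer and $k$ the residue
field. Since $\PP^{n-1}(K)$ is compact, the systems having a non-trivial zero form
a closed set. The systems with $\mathcal{J}(f) \not= 0$ are dense, so it suffices
to treat those. Among the systems $UfT$ having coefficients in $\OO$, where
$U \in \GL_r(K)$ and $T \in \GL_n(K)$, choose one for which the valuation of
$\mathcal{J}$ is minimal. Call it $f$ again, and let $\overline f$ be its
reduction modulo $\pi$.

Let $S \subset k^r$ be a subspace of dimension $s$, and $L' \subset k^n$ a
subspace of codimension $c$, such that $\overline f_\lambda|_{L'}$ is the zero
form for all $\lambda \in S$. We claim that
\begin{equation}\label{Minimality}
c \geq \frac{n}{2r} \, s .
\end{equation}
Indeed, acting by $\GL_n(\OO) \times \GL_r(\OO)$, we may assume that
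$\overline f_1,\ldots,\overline f_s$ belong to the ideal $(x_1,\ldots,x_c)$.
Substitute $\pi x_j$ for $x_j$ when $j \leq c$, and then divide the first $s$
forms by $\pi$. The new system has coefficients in $\OO$, and the valuation of
$\mathcal{J}$ has changed by $m(2c-ns/r)$. By minimality, this number is not
negative.

Now let $(S,L)$ be a null pair for $\overline f$ over $k$. If $p$ is odd,
(\ref{Minimality}) applies to $L'=L$ and gives $\codim L \geq 8 \dim S$. If $p=2$,
then, $k$ being perfect, $\overline f_\lambda|_L$ is the square of a linear form
for each $\lambda \in S$. Let $\lambda$ run through a basis of $S$, and let
$L' \subset L$ be the common kernel of these linear forms. Then
(\ref{Minimality}) gives
$$
\codim L + \dim S \geq \codim L' \geq 9 \dim S .
$$
In both cases, $\overline f$ has slope at least $8$ over $k$. By Theorem
\ref{FiniteFieldTheorem}, it has a non-singular zero $a \in k^n$, and $a \not= 0$
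because the Jacobian matrix vanishes at the origin. By Hensel's lemma, $a$ lifts
to a non-trivial zero of $f$ in $\OO^n$.
\end{proof}

\subsection{Function fields and rational points}

Since the bound is linear in $r$, the classical argument of Tsen and Lang
\cite{La52} carries it over to function fields. For a single form, the sharper
bound $2^{m+2}$ is due to Leep \cite{Le13}.

\begin{corollary}
Let $F$ be a field of transcendence degree $m$ over $\Q_p$. Then any $r$
quadratic forms over $F$ in more than $18 \cdot 2^m r$ variables have a
non-trivial common zero.
\end{corollary}

\begin{proof}
Say that a field {\em admits the constant $c$} if, for all $r$, any $r$ quadratic
forms in $n>cr$ variables over it have a non-trivial common zero. The field $\Q_p$
admits the constant $18$. A system of $r$ forms in $n$ variables over an extension
of degree $e$ amounts to a system of $er$ forms in $en$ variables over the base
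field. Hence the property passes to finite, and so to all algebraic, extensions.
If $E$ admits $c$, then $E(t)$ admits $2c$. Indeed, after clearing denominators,
the search for a zero in polynomials of degree less than $N$ leads to $2rN+O(1)$
quadratic forms in $nN$ variables over $E$. If $n>2cr$, these have a non-trivial
common zero for large $N$. Induction on $m$ finishes the proof.
\end{proof}

\begin{corollary}\label{GlobalCorollary}
Let $V \subset \PP^{n-1}_\Q$ be a smooth complete intersection of $r$ quadrics,
with $n \geq 18r$. If $V$ has a real point, then it has a rational point.
\end{corollary}

\begin{proof}
By Theorem \ref{MainTheorem}, $V$ has a point over every $\Q_p$. By \cite{RM18},
smooth complete intersections of $r$ quadrics over $\Q$ in $n \geq 9r$ variables
satisfy the Hasse principle.
\end{proof}

\ssk
We close with two comments on the questions raised in the introduction.

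\ssk
1. For odd $p$, a minimal system in more than $4r$ variables has slope greater
than $2$ over $k$, whereas we need slope $8$. One factor $2$ is lost in Theorem
\ref{NonVanishingTheorem}, and another in Lemma \ref{DescentLemma}. The slope can
indeed be halved by scalar extension: an anisotropic binary form has slope $2$
over $k$ and slope $1$ over $\kb$. However, Chapter 2 relies only on the
conclusion of Lemma \ref{RankLemma}. A direct proof of that conclusion from a
weaker hypothesis over $k$ would improve our constants.

\ssk
2. Chapter 1 applies without change to forms of any degree. The step that does not
carry over is Lemma \ref{RankLemma}, which uses the fact that the radical of a
quadratic form is a {\em linear} space. In higher degree a form can have a large
non-linear singular locus, and minimization under linear changes of variables
does not exclude this.

\end{document}
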